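\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{claim}[1]
 {\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\smallskip}

\begin{document}
\title[Singular cycles in the infinitesimal Hilbert problem]
{Singular cycles in the infinitesimal Hilbert problem:
an explicit bound, and no polynomial one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a real polynomial of degree $d+1$, generic at infinity, with
nondegenerate real critical points. We bound explicitly the number of limit
cycles, including those born from polycycles, in a small perturbation of $dH$
of degree $d$ that is nonconservative along every real cycle. The bound is
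doubly exponential in $d$, and polynomial when the number of saddles on a level
curve is bounded. We then show that such perturbations can have as many limit
cycles as a sum of products of sparse polynomials has sign changes. Combined
with a recent preprint disproving the real $\tau$-conjecture, this excludes
every polynomial bound and answers Smale's thirteenth problem in the negative.
\end{abstract}
\maketitle

\section*{Introduction}

Let $H\in\R[x,y]$ have degree $d+1$, where $d\ge2$, and assume that
\smallskip

\noindent$(*)$ \emph{the top homogeneous part $H_{d+1}$ has no multiple factor,
and the real critical points of $H$ are nondegenerate.}
\smallskip

Fix a real polynomial $1$-form $\eta_0$ of degree at most $d$. We study
\[
\omega_\nu=d\widetilde H+\e\eta,\qquad \nu=(\e,\widetilde H-H,\eta-\eta_0),
\]
where $\deg\widetilde H\le d+1$, $\deg\eta\le d$ and $\nu$ is small.

A \textbf{polycycle} $\Gamma\subset\{H=c\}$ is a closed oriented path of saddle
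connections, none used twice. Its $j$-th corner bounds a sector in which $H-c$
has a sign $\sigma_j$. Choose transversals $\Sigma_1,\dots,\Sigma_k$ to the
successive connections, and put $\Sigma_{k+1}=\Sigma_1$. For small $t$ with
$\sigma_jt>0$, an arc of $\{H=c+t\}$ joins $\Sigma_j$ to $\Sigma_{j+1}$.
Continued to $\Im t>0$, these arcs form a loop on the complex level curve. Let
$I_\Gamma(t)$ be the integral of $\eta_0$ over this loop. If all $\sigma_j$ are
equal, $\Gamma$ bounds an annulus of ovals and $I_\Gamma$ is the Abelian
integral of that annulus. Otherwise we call $\Gamma$ \textbf{two-sided}. We
assume that
\smallskip

\noindent$(**)$ \emph{the integral of $\eta_0$ does not vanish identically on
any annulus of ovals, and $I_\Gamma\not\equiv0$ for every two-sided polycycle.}
\smallskip

Let $\kappa$, with $1\le\kappa\le d^2$, bound the number of saddles on a
connected component of a real level curve. Let $Z(d)$ be the maximal total
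number of isolated zeros, with multiplicity, of an Abelian integral over the
regular ovals, in these degrees.

\begin{claim}{Theorem 1}
Assume $(*)$ and $(**)$. For small $\nu$, the number of limit cycles of
$\omega_\nu$ in $\R^2$, counted with multiplicity, is at most
\[
Z(d)+d^{\,(44\kappa)^{2\kappa+2}}.
\]
\end{claim}

One has $Z(d)\le2^{2^{\mathrm{poly}(d)}}$ by [BNY], and $Z(d)<13d^{12}$ by
[DLS, Theorem 1.1]. With the latter estimate, the bound is polynomial in $d$ for
fixed $\kappa$, and is $2^{2^{O(d^2\log d)}}$ in all cases.

This suggests asking for a polynomial bound independent of $\kappa$. Say that
$f\in\R[X]$ has \textbf{size} $s$ if
\[
f=\sum_{i=1}^s\prod_{j=1}^s f_{ij},
\]
where each $f_{ij}$ has at most $s$ monomials, of arbitrary degrees. Let
$\tau(s)$ be the largest number of sign changes of such an $f$ on $(0,1)$.

\begin{claim}{Theorem 2}
Let $s\ge2$ and $d\ge160s^6$. There are a polynomial $H$ of degree $d+1$, Morse
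on $\C^2$, and an analytic family of forms $\eta_\e$ of degree at most $d$, such
that $(*)$ and $(**)$ hold and $dH+\e\eta_\e$ has at least $\tau(s)$ limit
cycles for every small $\e>0$. They are all born from one polycycle, which
bounds an annulus.
\end{claim}

Koiran's real $\tau$-conjecture [Ko] asserts that a nonzero polynomial of size
$s$ has at most $s^{O(1)}$ distinct real roots. It is disproved in the preprint
[NP, Theorem 1.1 and \S5.1]. We use that result, without reproving it, in the
following statement and nowhere else.

\begin{claim}{Corollary}
The bound in Theorem 1 cannot be replaced by a polynomial in $d$. In
particular, there is no constant $q$ such that, for every $d\ge2$, all planar
polynomial vector fields of degree $d$ have at most $d^q$ limit cycles.
\end{claim}

Indeed, let $f\ne0$ have size $s$ and $R$ distinct real roots. After a
substitution $X\mapsto\pm CX$, at least $(R-1)/2$ of them lie in $(0,1)$. Adding
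a small constant of suitable sign gives at least that many sign changes. So
$R\le2\tau(s+1)+1$, and $\tau$ is not polynomially bounded.

Theorem 1 rests on two lemmas.

\begin{claim}{Lemma 1}
Let $I\not\equiv0$ be the integral of $\eta_0$ over a continuous family of loops
on the complex curves $\{H=h\}$. Its leading exponent in $h-c$ at a critical
value $c$, and in $1/h$ at infinity, is at most $d^6$.
\end{claim}

\begin{claim}{Lemma 2}
Let $\Gamma$ have $k$ corners, and let $m$ be an integer such that
$|I_\Gamma(i\rho)|>\rho^m$ for small $\rho>0$. For small $\nu$ with $\e\ne0$, at
most $\max(m,2^{8k})^{(22k)^{k+1}}$ periodic orbits of $\omega_\nu$, counted
with multiplicity, follow $\Gamma$ in a fixed small neighbourhood of it.
\end{claim}

Theorem 2 rests on two more. A \textbf{letter} is a family of germs at $t=0^+$
of the form
\begin{equation}\label{letter}
g(t)=t\,(1-\alpha c\,\e^pt^\alpha)^{-1/\alpha},\qquad\alpha=p+\e a,
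\end{equation}
with $p\ge1$ an integer and $a,c\in\R$. It is the time-one map of the field
$c\,\e^pt^{1+\alpha}\partial_t$, so its inverse is again a letter.

\begin{claim}{Lemma 3}
Let $f$ have size $s\ge2$. There are a composition $W$ of $k$ letters, with
$3\le k\le4s^4$, an integer $1\le\ell\le2s^2-5$ and a constant $\gamma\ne0$ such
that, for every $X\in(0,1)$,
\[
(\e t)^{-\ell}\log\frac{W(t)}t\longrightarrow\gamma f(X)
\qquad\text{as }\e\to0^+,\quad t=X^{1/\e}.
\]
\end{claim}

\begin{claim}{Lemma 4}
Let $W$ be a composition of $k\ge3$ letters, let $n\ge1$, and let
$d\ge(20n+21)k$. There are a polynomial $H$ of degree $d+1$, Morse on $\C^2$,
and an analytic family $\eta_\e$ of degree at most $d$, satisfying $(*)$ and
$(**)$, such that $dH+\e\eta_\e$ has an invariant convex polygon with inner
return map
\[
P(t)=W(t)\,(1+O(t^n))
\]
in a suitable coordinate $t>0$, uniformly for small $\e$.
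\end{claim}

Khovanskii and Varchenko proved that $Z(d)$ is finite [K], [V]. Mourtada [M1]
stated the existence of a bound depending only on $d$ that includes singular
cycles, for $\widetilde H=H$ Morse on $\C^2$. His argument depends on [M2] and
gives no explicit value. The preprint [O] gives a uniform bound for all fields of
degree $d$, again ineffective. Estimates in terms of Abelian integrals were known
for one saddle (see [R]) and for two [G2]. Two saddles already produce limit
cycles that do not come from zeros of the integral [DR]. The question in the
Corollary is Smale's thirteenth problem [S]. The best earlier lower bound that
we know is Lundberg's $\lfloor d/12\rfloor^4$ [L].

In [M1], hypothesis $(**)$ is made on annuli only, and the return maps studied
there are those of annuli. We show in \S5 that this does not control two-sided
polycycles. Our proof counts cycle by cycle. Under the weaker hypothesis it
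therefore gives the same bound for all limit cycles except those following a
two-sided polycycle with $I_\Gamma\equiv0$. For these we have no explicit bound.

The plan of replacing a return map by fewnomials, of a degree that is raised at
each new scale, comes from [M1]. We carry it out with functions of one complex
variable and use no result of [M1], [M2] or [O]. The use of commutators to
multiply, in Lemma 3, is the device of Barrington [Ba] and of Ben-Or and Cleve
[BC]. Commutators also underlie the higher Melnikov functions of [G1].

\section{Proof of Lemma 1}

This is the classical Wronskian argument, as in [M1], with the count made
explicit. We use the following standard facts [AGV]. Under $(*)$, $H$ is a
locally trivial fibration over the complement of at most $d^2$ critical values,
and the first homology of the fibre has rank $d^2$. Near a critical value, the
branches of $I$ are bounded in sectors and expand in rational powers and
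logarithms. At infinity they are $O(|h|)$ and expand in powers of
$h^{-1/(d+1)}$.

Complete $I$ to a basis of the span of its branches. Let $q\le d^2$ be the
dimension, $w$ the Wronskian, and $r=q(q-1)/2$. Each local monodromy multiplies
$w$ by a root of unity. So a power of $w$ is rational, and the orders of $w$ on
the sphere add up to zero. The order is at least $0$ at regular values, at least
$-r$ at critical values, and at least $r-q$ at infinity. If $I$ has leading
exponent $\alpha>0$ at a critical value or at infinity, the lower bound at that
point increases by at least $\alpha$. Hence
$\alpha\le(d^2-1)r+q\le d^6$. \qed

\section{Proof of Lemma 2}

We argue with sequences and omit their index. Statements are meant for large
values of the index, and $o(1)$ tends to zero uniformly in the other variables.
Constants denoted by $C$, $c$ or $O(\cdot)$ may depend on all fixed data, but not
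on the index. They do not enter the final count.

The \'Ecalle--Roussarie compensator will be used in the form
\[
\theta(x)=(x^{1+\mu}-x)/\mu,\qquad \theta(x)=x\log x\ \text{ if }\mu=0 .
\]
For small $x$ of bounded argument, $|\theta(x)|\le C|x|^{1-|\mu|}|\log x|$. Also
\begin{equation}\label{theta}
\theta(xE)=E^{1+\mu}\theta(x)+x\,\theta(E).
\end{equation}

Let $\e\ne0$, $s$ and $\mu$ be real sequences tending to $0$, and let
$\sigma=\pm1$. A \textbf{corner map} is a sequence
\[
T(t)=t+\e\,G(\sigma(t-s)),
\]
where $G$ is holomorphic for $0<|x|<c$, $|\arg x|<2\pi$, is real for $x>0$, and
has the following two properties for small $x$ in this sector.
\begin{enumerate}
\item[(D1)] For every $N$, $G(x)=P_N(x,\theta(x))+O(|x|^N)$, where $P_N$ is a
polynomial of degree at most $N$ with bounded coefficients.
\item[(D2)] $T(s+\sigma x)-T(s)=\sigma b\,x^{1+\mu}(1+O(|x|^{1/2}))$, where
$b\to1$.
\end{enumerate}

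Given corner maps $T_1,\dots,T_k$ with the same $\e$, put
\[
\delta(t)=\bigl(T_k\circ\dots\circ T_1(t)-t\bigr)/\e ,
\]
using the principal branch of each $G_j$.

\begin{claim}{Main Theorem 2.1}
Suppose that $\rho\to0^+$, that $|\e|+\max|s_j|=o(\rho)$, and that
$|\delta(i\rho)|\ge\rho^m$ for a fixed integer $m$. Then $\delta$ has at most
$\max(m,2^{8k})^{(22k)^{k+1}}$ zeros, with multiplicity, on the part of
$(-\rho/3,\rho/3)$ where it is defined.
\end{claim}

\subsection{Proof of Theorem 2.1}\mbox{}

\step{(a) Centering at a singular orbit.}
Let $J$ be the set of $t\in(-\rho,\rho)$ at which the arguments of all the $G_j$
are positive. The $T_j$ are increasing and equal to $t+O(\e)$. So $J$, if
nonempty, is an interval. At each endpoint other than $\pm\rho$, the argument of
some $G_j$ vanishes. Such an endpoint is $o(\rho)$, and there is at least one.
Using the symmetry $t\mapsto-t$, it suffices to write $J=(t_0,t_0+l)$ with
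$t_0=o(\rho)$, to count the zeros in $(t_0,t_0+l/2]$, and to double the result.

Put $t_j=T_j(t_{j-1})$ and $a_j=\sigma_j(t_{j-1}-s_j)\ge0$. At least one $a_j$
is zero. The orbit of $t_0+z$ consists of the points $t_j+z_j$, where $z_0=z$
and
\begin{equation}\label{orbit}
x_j=a_j+\sigma_jz_{j-1},\qquad z_j=z_{j-1}+\e\bigl(G_j(x_j)-G_j(a_j)\bigr).
\end{equation}
By (D2) and Cauchy's estimates, $T_j'(s_j+\sigma_jx)=(1+o(1))|x|^{\mu_j}$ for
$x=O(\rho)$ with $|\arg x|<\pi$. Integrating from $a_j$ to $x_j$ gives
\begin{equation}\label{radial}
z_j=(1+o(1))\,z_{j-1}\max(a_j,|z_{j-1}|)^{\mu_j}
\qquad\text{if }x_j\notin(-\infty,0].
\end{equation}
Here we used that $\int_0^1|a+uw|^\mu du\to1$ as $\mu\to0$, uniformly for
$\max(a,|w|)=1$. By induction,
\[
z_j=(1+o(1))\,\phi_j(|z|)\,z/|z|,
\]
where $\phi_j(r)=r^{1+o(1)}$ and $\log\phi_j$ has slope $1+o(1)$ in $\log r$.

Put $z=ie^{-\zeta}$, $L_0=-\log\rho$, and
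\[
S=\{\Re\zeta>L_0-2,\ |\Im\zeta|<1\}\cup
\{\Re\zeta>-\log(0.9\,l),\ |\Im\zeta-\tfrac\pi2|<1\}.
\]
On $S$, the point $x_j$ is at distance at least $c|z_{j-1}|$ from
$(-\infty,0]$. This follows from $\arg z_{j-1}=\arg z+o(1)$, except on the second
half-strip when $\sigma_j=-1$. In that case the definition of $J$ gives
$\phi_{j-1}(l)\le(1+o(1))a_j$, and so $|z_{j-1}|\le0.95\,a_j$. Therefore
\[
h(\zeta)=\delta(t_0+z)=\sum_jG_j(x_j)
\]
is holomorphic and uniformly bounded on $S$. We must count its zeros on the
half-line $\Im\zeta=\pi/2$, $\Re\zeta\ge-\log(l/2)$.

For real $L\ge L_0$, put $\|h\|_L=\max_{|\zeta-L|\le1/4}|h|$. Call $L$
\textbf{$M$-good} if $\|h\|_L\ge e^{-ML}$. By hypothesis $L_0$ is $m$-good. We
shall prove that every $L\ge L_0$ is $M_*$-good for an explicit $M_*$.

\step{(b) Pfaffian models and short intervals.}

\begin{claim}{Lemma 2.1.1}
Fix $N\ge2^{8k}$. There is a holomorphic function $\tilde h$ on $S$ with
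$|h-\tilde h|\le e^{-(N-1)\Re\zeta}$, which either is constant or takes each
value at most $N^{16k}$ times, with multiplicity.
\end{claim}

\begin{proof}
Write $G_j=P_{N,j}+R_j$ as in (D1). Let $\widetilde G_j$ be $P_{N,j}$ plus the
Taylor polynomial of degree $N-1$ of $R_j$ at $a_j$, omitted if $a_j=0$. Then
\[
|G_j(x)-\widetilde G_j(x)|\le C|x-a_j|^N\qquad(|\arg x|<\pi).
\]
For $|x-a_j|\le a_j/4$ this is Cauchy's estimate. Elsewhere it follows from
$R_j=O(|x|^N)$ and $R_j^{(i)}(a_j)=O(a_j^{N-i})$.

Define $\tilde x_j,\tilde z_j$ by \eqref{orbit}, with
$\widetilde G_j(\tilde x_j)$ in place of $G_j(x_j)$, and put
$\tilde h=\sum\widetilde G_j(\tilde x_j)$. Near $x_j$ the derivative of $T_j$ has
modulus $|z|^{o(1)}$. Hence $|\tilde z_j-z_j|\le|\e||z|^{N-o(1)}$ by induction.
Since $\e(\tilde h-h)=\tilde z_k-z_k$, the approximation follows.

We use Khovanskii's theorem in the following form ([K]; [GV, Theorem 3.1]).
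Consider $n$ equations on $\R^n$, polynomial of degree at most $\beta$ in the
coordinates and in a Pfaffian chain of length $r$ and degree $\alpha$. They have
at most $2^{r(r-1)/2}\beta^n(n\alpha+n\beta)^r$ nondegenerate solutions.

Write $\log\tilde x_j=u_j+iv_j$ with $|v_j|<\pi$, and take $u_j$ and
$y_j=\tan(v_j/2)$ as real unknowns. The functions
\[
(1+y_j^2)^{-1},\quad v_j,\quad\tan(\mu_jv_j/2),\quad\cos^2(\mu_jv_j/2),
\quad e^{u_j},\quad e^{\mu_ju_j}
\]
form a chain of length $6k$ and degree $3$. Both $\tilde x_j$ and
$\theta(\tilde x_j)$ are polynomials of degree at most $6$ in these functions
and the unknowns. The $k-1$ relations between consecutive $\tilde x_j$, together
with $\tilde h=w$, give $2k$ real equations of degree at most $6N$. Simple roots
of $\tilde h=w$ give distinct nondegenerate solutions, so their number is at most
\[
2^{18k^2}(6N)^{2k}(6k+12kN)^{6k}\le N^{16k}.
\]
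Perturbing $w$ gives the same bound with multiplicity.
\end{proof}

Let $S'$ be the union of the two half-strips obtained by moving the sides of
those of $S$ inwards by $1/10$. The next estimate is of a type classical for
multivalent functions [H].

\begin{claim}{Lemma 2.1.2}
Let $f\not\equiv0$ be holomorphic on $S$, and either constant or at most
$p$-valent. Its zeros lie in a union $B$ of open discs with disjoint closures and
total radius at most $1/100$, such that
\[
|f(\zeta_1)|\ge c(p)\,e^{-130p|\zeta_1-\zeta_0|}\,|f(\zeta_0)|
\qquad(\zeta_0\in S',\ \zeta_1\in S'\setminus B).
\]
\end{claim}

\begin{proof}
Suppose $f$ has no zero in a disc of radius $R$ contained in $S$. The image of
this disc under $\log f$ contains no disc of radius greater than $\pi p$.
Landau's constant is at least $1/2$, so $|f'/f|\le2\pi p/R$ at the centre.

Start with discs of radius $1/(100p)$ around the zeros. Whenever two closures
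meet, replace the two discs by one containing them, of radius at most the sum of
their radii. This gives $B$. If $\zeta_0\in B$, the maximum principle lets us
move it to $\partial B$. Join the two points by horizontal and vertical segments
in $S'$, making detours along $\partial B$. The path has length at most
$|\zeta_1-\zeta_0|+C$. Its part within $1/20$ of a zero has length at most $Cp$,
and there $|f'/f|\le200\pi p^2$. On the rest, $|f'/f|\le40\pi p<130p$.
Integrating along the path gives the claim.
\end{proof}

\begin{claim}{Lemma 2.1.3}
Fix an integer $M\ge2^{8k}$. If $L$ is $M$-good, every point of
$[L,(1+M^{-20k})L]$ is $(M+1)$-good.
\end{claim}

\begin{proof}
Take $N=2M$ and $p=N^{16k}\le M^{18k}$. Then $\|\tilde h\|_L\ge e^{-ML}/2$ and
$130pM^{-20k}<1/2$. No disc of radius $1/4$ is contained in $B$. Lemma 2.1.2
therefore gives $\|\tilde h\|_{L'}\ge e^{-(M+1/2)L}$ for every $L'$ in the
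interval. The error $h-\tilde h$ is negligible in comparison.
\end{proof}

\step{(c) Exponential polynomials and long intervals.}
Put $L_j=-\log a_j\in(L_0,\infty]$ for $1\le j\le k$. By an
\textbf{exponential polynomial} we mean a sequence of linear combinations of
functions $\zeta^be^{-\alpha\zeta}$, with $b\ge0$ an integer and $\alpha$
\emph{real}. The number of terms, $b$ and $|\alpha|$ must be bounded along the
sequence. The coefficients are arbitrary.

\begin{claim}{Lemma 2.1.4}
Fix $\beta>0$ and $K$. Let $L_0\le A<A'\le\infty$, and suppose that each $L_j$ is
at most $(1-\beta)A$ or at least $(1+\beta)A'$. Then there is an exponential
polynomial $E$ such that
\[
|h-E|\le e^{-K\Re\zeta}\qquad\text{for }A-1<\Re\zeta<A'+1,\ |\Im\zeta|<1 .
\]
\end{claim}

\begin{proof}
Call a sequence of functions on this rectangle \emph{expandable} if it is
bounded by $|z|^{-C}$ and has such an approximation for every $K$. Call it
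\emph{small} if it is bounded by $|z|^c$ with $c>0$. Expandable functions form a
ring. By Taylor's formula, a function holomorphic and uniformly bounded on a
fixed disc around $0$, evaluated at a small expandable function, is expandable.

We prove by induction that $G_j(x_j)$ is expandable and that
\[
z_j=C_jz^{\alpha_j}(1+e_j),
\]
where $C_j\ne0$ is independent of $z$, $\alpha_j$ is real and tends to $1$, and
$e_j$ is small and expandable. Once $G_j(x_j)$ is expandable, so is $z_j$, by
\eqref{orbit}. It then suffices to find a monomial that approximates $z_j$ with
small relative error.

Suppose $L_j\ge(1+\beta)A'$. Then $x_j=X(1+e)$, where
$X=\sigma_jC_{j-1}z^{\alpha_{j-1}}$ and $e=e_{j-1}+a_j/X$ is small and
expandable. By \eqref{theta}, $\theta(x_j)$ is expandable. By (D1), so is
$G_j(x_j)$. By (D2), the required monomial is $\sigma_jb_jX^{1+\mu_j}$.

Suppose $L_j\le(1-\beta)A$. Then $x_j=a_j(1+e)$, where $e=\sigma_jz_{j-1}/a_j$ is
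small and expandable. The function $e\mapsto G_j(a_j(1+e))$ is holomorphic and
uniformly bounded for $|e|<1/2$, so $G_j(x_j)$ is expandable. Finally
$z_j=T_j'(t_{j-1})z_{j-1}(1+O(e))$.

This completes the induction, and $h=\sum G_j(x_j)$ is expandable.
\end{proof}

\begin{claim}{Lemma 2.1.5}
Let $E$ be an exponential polynomial, let $1\le A<A_1<L$, and put
$\lambda=(A_1-A)/(L-A)$. Then
\[
\|E\|_{A_1}\le CA_1^C\,\|E\|_A^{1-\lambda}\,\|E\|_L^\lambda .
\]
\end{claim}

\begin{proof}
For some bounded $q$, the vector $Y=(E,E',\dots,E^{(q-1)})$ satisfies $Y'=DY$,
where $D$ is a constant matrix with bounded entries and real spectrum. This
equation and Cauchy's estimates give $|Y(x)|\asymp\|E\|_x$ for real $x$. Putting
$D$ in unitary triangular form gives $\|e^{iyD}\|\le C(1+|y|)^q$ for real $y$.
Thus $Y(\zeta)/(\zeta-A+1)^q$ is bounded by $C|Y(x)|$ on each line
$\Re\zeta=x\ge A$. Apply Hadamard's three-lines theorem.
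\end{proof}

\step{(d) End of the proof.}
Let $L_0=\Lambda_0<\dots<\Lambda_q=\infty$ be the distinct values among
$L_0,\dots,L_k$, so that $q\le k$. We claim that if $\Lambda_i$ is $M$-good, with
$M\ge2^{8k}$, then every finite point of $[\Lambda_i,\Lambda_{i+1}]$ is
$M^{22k}$-good. Put
\begin{gather*}
\vartheta=M^{-20k},\qquad A=(1+\vartheta/2)\Lambda_i,\qquad
A_1=(1+\vartheta)\Lambda_i,\\
M'=4M^{20k+1},\qquad A'=\Lambda_{i+1}/(1+M'^{-20k}).
\end{gather*}
By Lemma 2.1.3, all points of $[\Lambda_i,A_1]$ are $(M+1)$-good.

If $A'>A_1$, apply Lemma 2.1.4 on $[A,A']$ with $K=2M'$. Then $\|E\|_A\le C$ and
$\|E\|_{A_1}\ge e^{-(M+1)A_1}/2$. For finite $L\in(A_1,A']$, Lemma 2.1.5 gives
$\|E\|_L^\lambda\ge e^{-(M+2)A_1}$, with $\lambda\ge\vartheta\Lambda_i/(2L)$.
Hence
\[
\|E\|_L\ge\exp(-3M^{20k+1}L),
\]
and $L$ is $M'$-good.

In either case, all finite points from $\Lambda_i$ to $\max(A_1,A')$ are
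$M'$-good. If $\Lambda_{i+1}<\infty$, Lemma 2.1.3 with $M'$ covers the rest of
the interval. Since $M'+1\le M^{22k}$, the claim follows.

Every $L\ge L_0$ is therefore $M_*$-good, where $M_*=\max(m,2^{8k})^{(22k)^k}$.
Take the model $\tilde h$ with $N=2M_*$. Lemma 2.1.2, applied at bounded
distance, gives
\[
|\tilde h(\zeta)|\ge c\,e^{-M_*\Re\zeta}>|h(\zeta)-\tilde h(\zeta)|
\qquad\text{on }S'\setminus B .
\]
So the zeros of $h$ on our half-line lie in discs of $B$, and the closures of
these discs lie in $S'$. By Rouch\'e's theorem there are at most $(2M_*)^{16k}$
such zeros. Twice this number is at most $M_*^{22k}$, which is the stated bound.
\qed

\subsection{Application to the polycycle}

Use $t=\widetilde H-c$ as coordinate on the transversals. Let $T(t,\nu)$ be the
transition from $\Sigma_j$ to $\Sigma_{j+1}$. Let $s(\nu)$ be the position of the
stable separatrix, and $1+\mu(\nu)$ the hyperbolicity ratio of the saddle. For
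$\e=0$ we have $T=\mathrm{id}$ and $\mu=0$. We check that $T$ is a corner map
along any real sequence $\nu\to0$ with $\e\ne0$. To do so we allow complex $\nu$.

Fix $N$. In Dulac's normal form of finite order (see [R, Chapter 5]), with
coordinates holomorphic in $\nu$ and real for real $\nu$, the foliation is
\[
\dot v=v,\qquad
\dot w=-w\Bigl(\mu+\sum_{i=1}^Nc_iw^i+w^{N+1}g(u,v)\Bigr),\qquad w=uv .
\]
After scaling, this holds for $|u|,|v|\le2$, and the corner is $u,v>0$.

Start at $(u,v)=(1,\xi)$, with $\xi$ small and $|\arg\xi|<3\pi$. Let the time $r$
run along the segment from $0$ to $-\log\xi$, so that $v$ ends at $1$. As long as
$|w|\le|\xi|^{3/4}$ and $|u|\le2$, integration gives
\[
w=\xi e^{-\mu r}(1+O(|\xi|^{1/2})),\qquad u=e^{-(1+\mu)r}(1+O(|\xi|^{1/2})).
\]
Both inequalities therefore persist, and the final value is
$u=\xi^{1+\mu}(1+O(|\xi|^{1/2}))$. By Gronwall's inequality, dropping $g$ changes
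it by $O(|\xi|^{N+1})$.

In the equation without $g$, put $y=\xi(e^{-\mu r}-1)/\mu$ and
$w=(\xi+\mu y)q$. Then
\[
\frac{dq}{dy}=\sum_{i=1}^Nc_i(\xi+\mu y)^{i-1}q^{i+1},\qquad q(0)=1,
\]
and $y$ ends at $\theta(\xi)$. So the final value is a holomorphic function of
$(\xi,\theta(\xi),\nu)$.

The passages from $\Sigma_j$ to $\{u=1\}$ and from $\{v=1\}$ to $\Sigma_{j+1}$
are holomorphic diffeomorphisms. This gives (D2). By \eqref{theta} it also gives
\[
T(s+\sigma x)-s-\sigma x=P(x,\theta(x))+O(|x|^{N+1/2}),
\]
where $\deg P\le N$, and both $P$ and the remainder are holomorphic in $\nu$. For
$\e=0$ the left side vanishes. The functions $x^{a+b}\log^bx$ are asymptotically
independent, so $P$ and the remainder vanish too. The Schwarz lemma allows us to
divide both by $\e$, which gives (D1).

Since $d\widetilde H=-\e\eta$ along orbits, the limit of $G_j(\sigma_jt)$ as
$\nu\to0$ is minus the integral of $\eta_0$ over the $j$-th arc. By analytic
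continuation, $\delta(i\rho)\to-I_\Gamma(i\rho)$ for each fixed small $\rho>0$.

If Lemma 2 failed, there would be a sequence $\nu\to0$ for which $\delta$ has
more zeros than allowed, all tending to $0$. Let $\rho\to0$ so slowly that these
zeros, $\e$ and the $s_j$ are $o(\rho)$, and that $|\delta(i\rho)|\ge\rho^m$.
This contradicts Theorem 2.1. \qed

\subsection{Proof of Theorem 1}

For $\e=0$ there are no limit cycles, so let $\e\ne0$. In the chart
$(u,v)=(1/x,y/x)$, the unperturbed field has eigenvalues proportional to $1$ and
$d+1$ at a simple real zero of $H_{d+1}$. Such a point is a hyperbolic node. If
there is one, every point of the equator lies in the forward or backward basin of
a node. Then, for small $\nu$, all periodic orbits stay in a fixed compact subset
of $\R^2$. If there is none, the equator is a regular cycle.

Suppose the bound is exceeded along a sequence $\nu\to0$. Choose a fixed number
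of limit cycles that together exceed it. After passing to a subsequence, each of
them tends to a regular oval, a centre or the equator, or passes near a
separatrix. In the last case it follows successive separatrices. These are
bounded, and a periodic orbit meets each transversal at most once, so it follows
a polycycle. We count the three kinds of contribution.

\emph{Regular ovals.} The displacement divided by $\e$ is analytic and tends to
$-I$. These contribute at most $Z(d)$.

\emph{Centres and the equator.} The same quotient is analytic in the polar
radius $r$ at a centre, and in $1/r$ at the equator. By Lemma 1, its limit has
order at most $2d^6$ and $(d+1)d^6+d+2$ respectively. These contribute at most
$2d^7(d^2+1)$.

\emph{Polycycles.} A polycycle is determined by one of its connections and by a
pairing of incoming and outgoing separatrices at each saddle of its component.
So there are at most $2^{\kappa+1}d^2$ of them, each with $k\le2\kappa$. By
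Lemma 1, Lemma 2 applies with $m=d^6+1$. Each contributes at most
$d^{16\kappa(44\kappa)^{2\kappa+1}}$.

The sum is at most $Z(d)+d^{(44\kappa)^{2\kappa+2}}$, a contradiction. \qed

\section{Proof of Lemma 3}

We treat $z=\e t$ and $X=t^\e$ as independent variables. Consider maps
\[
g:(z,X)\longmapsto(ze^{\phi_g},Xe^{\e\phi_g}),
\]
where $\phi_g(z,X,\e)$ is analytic near $\{z=\e=0,\ 0<X<1\}$ and vanishes for
$z=0$. Their germs form a group. They preserve the curve $(z,X)=(\e t,t^\e)$ and
act on it by $t\mapsto te^{\phi_g}$. Say that $g$ has \textbf{weight} $p$ and
\textbf{symbol} $\Phi$ if
\[
\phi_g=z^p\bigl(\Phi(X)+O(\e)+O(z)\bigr).
\]
The letter \eqref{letter} corresponds to
$\phi=-\alpha^{-1}\log(1-\alpha cz^pX^a)$. It has weight $p$ and symbol $cX^a$.

We have $\phi_{gh}=\phi_h+\phi_g\circ h$. Hence symbols add when maps of equal
weight are composed. If $g,h$ have weights $p,q$ and symbols $\Phi,\Psi$, then
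\begin{align*}
\phi_{gh}-\phi_{hg}&=(\phi_g\circ h-\phi_g)-(\phi_h\circ g-\phi_h)\\
&=z^{p+q}\bigl((p-q)\Phi\Psi+O(\e)+O(z)\bigr),
\end{align*}
because the displacement of $X$ carries an extra factor $\e$. The left side
equals $\phi_{[g,h]}\circ hg$, where $[g,h]=ghg^{-1}h^{-1}$. So $[g,h]$ has
weight $p+q$ and symbol $(p-q)\Phi\Psi$.

Let $b$ be the least power of two with $b\ge s$, so that $b\le2s-2$. Put
$f_{ij}=1$ for $s<j\le b$. Each $f_{ij}$ is the symbol of a composition $g_{ij}$
of $s$ letters of weight $j$, some possibly with $c=0$. For fixed $i$, combine
$g_{i1},\dots,g_{ib}$ in this order by a balanced binary tree of commutators. At
each node the right weight exceeds the left one. The result has $b^2s$ letters,
weight $\ell=b(b+1)/2\le2s^2-5$, and symbol $\gamma\prod_jf_{ij}$, where
$\gamma\ne0$ does not depend on $i$.

The composition $W$ of these $s$ maps has $k=b^2s^2\le4s^4$ letters, weight
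$\ell$ and symbol $\gamma f$. \qed

\section{Proof of Lemma 4 and of Theorem 2}

\step{(a) The form.}
Let $W=g_k\circ\dots\circ g_1$, where $g_j$ has data $p_j,\alpha_j,c_j$. Put
$K=20(n+1)$ and $\lambda_j=p_j/\alpha_j=1+O(\e)$.

Choose affine functions $l_1,\dots,l_{d+1}$ defining lines with no two parallel
and no three concurrent. We require that $\Pi=\{l_1>0,\dots,l_k>0\}$ be a convex
$k$-gon, whose sides lie on $l_1=0,\dots,l_k=0$ in the order of the Hamiltonian
flow. The other lines are generic and far away, and their $l_i$ are close to $1$
on a disc containing all intersections of the first $k$ lines. Put
\[
Q=l_1\cdots l_k,\qquad U=l_{k+1}\cdots l_{d+1},\qquad H=QU,\qquad
F=U\prod_{j\le k}l_j^{\lambda_j}.
\]
There is a critical point of $H$ at each of the $\binom{d+1}2$ vertices of the
arrangement, and one in each of its $\binom d2$ bounded faces. These are $d^2$
distinct points. By B\'ezout's theorem $H$ is Morse on $\C^2$, and $(*)$ holds.

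Let $u_j$ be an affine function that increases from $0$ to $1$ along the $j$-th
side. Let $\beta_0$ be a $1$-form of degree at most one, to be chosen in (d).
Define
\begin{equation}\label{form}
\omega=H\frac{dF}F+Q\sum_{j=1}^k\beta_j+\e\,Q^K\beta_0,\qquad
\beta_j=\Bigl(\frac Q{l_j}\Bigr)^K\sum_{i=1}^nb_{ji}\,l_j^i\,du_j .
\end{equation}
This is a polynomial form of degree at most $d$, since $d\ge(K+1)k$. We shall
choose the $b_{ji}$ analytic in $\e$ and zero at $\e=0$. Then
$\omega=dH+\e\eta_\e$.

\step{(b) Choice of the coefficients.}
Fix $j$, and use the coordinates $u=u_j$, $y=l_j$. Put $\chi=u(1-u)$ and
\[
Y=F^{1/\lambda_j}=y\,V(u,y).
\]
On the $j$-th side every other $l_i$ is at least $c\chi$, and only the two
adjacent ones tend to zero. Hence, for $0<u<1$ and small complex $\e$, the
function $V$ is holomorphic in a disc $|y|<c\chi$, on which
$|V/V(u,0)-1|<1/2$. Moreover $|V(u,0)|\ge c\chi^2$. By Rouch\'e's theorem, $y$ is
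a holomorphic function of $Y$ in a disc $|Y|<c'\chi^3$.

Write $-\beta_j/(\lambda_jU)=\Psi(u,Y)\,du$. On this disc $\Psi=O(\chi^K)$, so
Cauchy's estimates give, uniformly in $u$,
\begin{equation}\label{psi}
\Psi=\sum_{i=1}^n\psi_i(u)Y^i+O(|Y|^{n+1}),\qquad\psi_i=O(\chi^{K-3i}).
\end{equation}
Here $\psi_i$ is linear in $b_{j1},\dots,b_{ji}$. Let $A_j$ be the map from $u=0$
to $u=1$ defined by the equation
\begin{equation}\label{abel}
dY/du=\sum_{i=1}^n\psi_i(u)Y^{i+1}.
\end{equation}
For $1\le i\le n$, the coefficient of $Y^{i+1}$ in $A_j$ is
\[
-\frac{b_{ji}}{\lambda_j}\int_0^1\frac{(Q/l_j)^K}{UV^i}\Big|_{y=0}\,du
\]
plus a polynomial in $b_{j1},\dots,b_{j,i-1}$ with no constant term. All
coefficients are analytic in $\e$, and the integral is positive for real $\e$.

In the coordinate $Y=t^{1/\lambda_j}$, the letter $g_j$ is the analytic germ
\[
Y\longmapsto Y(1-\alpha_jc_j\e^{p_j}Y^{p_j})^{-1/p_j},
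\]
which is the identity for $\e=0$. Solve successively for $b_{j1},\dots,b_{jn}$
so that $A_j$ agrees with it modulo $Y^{n+2}$. The solutions are analytic in
$\e$ and vanish at $\e=0$.

\step{(c) The return map.}
The sides of $\Pi$ are invariant, and for small $\e$ the only singular points on
them are the vertices, which are hyperbolic saddles. So the inner return map is
defined, and one turn has uniformly bounded length. Use $t=F$ as coordinate on a
short segment entering $\Pi$ from the initial vertex of the first side. Along
orbits,
\begin{equation}\label{logF}
d\log F=-U^{-1}\Bigl(\sum_{j=1}^k\beta_j+\e\,Q^{K-1}\beta_0\Bigr).
\end{equation}
The right side has bounded coefficients, so $F\asymp t$ during the turn.

Put $\rho=t^{1/10}$. Within distance $\rho$ of a vertex, the right side of
\eqref{logF} is $O(\rho^K)=O(t^n)$.

Outside these discs, along the $j$-th side, we have $\chi\ge c\rho$ and
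$y\le t^{3/4}$. There the orbit is a graph over $u$, and
$Y\asymp t^{1/\lambda_j}=o(\chi^3)$. All terms of \eqref{logF} other than
$\beta_j$ are $O(y^{K-1})=O(t^n)$. By \eqref{psi}, the orbit satisfies
\eqref{abel} with an error $O(t^n)$ in $d\log Y$. Again by \eqref{psi}, the
omitted end intervals, of length $O(\rho)$, contribute $O(t^n)$ to $\log Y$ in
\eqref{abel}.

By Gronwall's inequality, the passage along the $j$-th side thus acts on $F$ as
$g_j$, with relative error $O(t^n)$. The letters are uniformly Lipschitz in
$\log t$. Composing the $k$ passages gives $P(t)=W(t)(1+O(t^n))$.

\step{(d) Hypothesis $(**)$.}
The form $\eta_0$ is $Q^K\beta_0$ plus a form independent of $\beta_0$. There are
finitely many annuli and polycycles. It suffices to find, for each of them, one
$\beta_0$ such that the integral of $Q^K\beta_0$ is not identically zero. A
generic $\beta_0$ then gives $(**)$.

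An oval of $H$ is convex, because $\log|H|$ is concave on each face. As $K$ is
even, we can take $\beta_0=(x-x_0)dy-(y-y_0)dx$ with $(x_0,y_0)$ inside the oval.

For a polycycle $\Gamma$ take $\beta_0=x\,dy$, and put $\Theta=Q^Kx\,dy$. Suppose
first that $\Gamma\subset\{Q=0\}$. On $H=t$ we have $\Theta=t^KU^{-K}x\,dy$, so
the integral of $\Theta$ is
\[
t^K\Bigl(\int_\Gamma U^{-K}x\,dy+o(1)\Bigr).
\]
Rounding the corners turns $\Gamma$ into a simple closed curve. So
$\int_\Gamma x\,dy$ is, up to sign, the area of a nonempty union of faces. Since
$U$ is close to $1$, the leading coefficient is nonzero.

Otherwise $\Gamma$ has a corner on one of the generic lines. Choose axes in which
the lines are $y=m_ix+q_i$. Let $\Phi_i(x)$ be the primitive of $\Theta$ on the
$i$-th line that vanishes at $x=0$. A corner leading from line $i$ to line $i'$,
at abscissa $x_{ii'}$, contributes $(\Phi_i-\Phi_{i'})(x_{ii'})$ to
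$\int_\Gamma\Theta$. A second corner at the same saddle contributes the same
amount.

Up to sign, this contribution is the integral of $d\Theta\ne0$ over the triangle
formed by the two lines and $x=0$. A monomial $x^a(y-m_{i'}x-q_{i'})^b$ of
$d\Theta$ gives a nonzero multiple of
$(q_i-q_{i'})^{a+b+2}(m_i-m_{i'})^{-a-1}$. So the contribution has a pole along
$m_i=m_{i'}$, which no other vertex has. For a fixed list of corners,
$\int_\Gamma\Theta$ is therefore a nonzero rational function of the generic
lines. There are finitely many lists, so we may assume that none of these
functions vanishes. This proves Lemma 4. \qed

\step{(e) Proof of Theorem 2.}
Choose $f$ of size $s$ that alternates in sign at points
$X_0<\dots<X_{\tau(s)}$ of $(0,1)$. Apply Lemma 3, and then Lemma 4 with
$n=\ell+1$. This is allowed because $(20\ell+41)k\le160s^6$.

At $t=X_i^{1/\e}$ we have $t/\e^\ell\to0$. Therefore
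\[
(\e t)^{-\ell}\log\frac{P(t)}t\longrightarrow\gamma f(X_i).
\]
For every small $\e>0$, the analytic function $P(t)-t$ thus changes sign at least
$\tau(s)$ times. Its zeros are isolated and give distinct limit cycles. \qed

\section{Remaining questions}

\step{(a) Two-sided polycycles with vanishing integral.}
Put $u=x^3-x$ and $v=y^3+y$, and take
\[
H=u^2+v^2,\qquad\eta_0=u\,dv-2C\,du .
\]
Here $d=5$, $H$ is Morse on $\C^2$, and $(*)$ holds. On each of the four annuli
the integral of $\eta_0$ is $\pm\pi H$. So the hypotheses of [M1] are satisfied.

The form $dH+\e\eta_0$ is the pull-back of $d((u-C\e)^2+v^2)+\e u\,dv$. Along an
orbit of the latter, the distance to $(C\e,0)$ changes by $O(\e)$ per turn, with
a constant independent of $C$. Let $a=2/\sqrt{27}$. For large $C$ and small
$\e>0$, an open family of orbits therefore leaves the line $u=a$, makes a turn,
and returns to it without reaching $u=-a$. The map $x\mapsto u$ has a fold over
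$u=a$, so each such arc lifts to a closed orbit. These orbits follow the
two-sided polycycle $\Gamma$ that surrounds the left and middle centres. By
Lemmas 1 and 2, $I_\Gamma\equiv0$.

Thus, when $(**)$ is assumed on annuli only, the perturbed field can still have
a band of closed orbits. Bounding the limit cycles born from such a band is a
question of the same nature as the centre problem, and we leave it open.

\step{(b) The double exponential.}
For general corner maps, the bound in Theorem 2.1 must be doubly exponential in
$k$. For $M\ge2$, let $\mathcal V$ be spanned by $1$, $x$ and the functions
$x^a\log^bx$ with $2\le a<M$ and $0\le b\le a$. Its dimension is
$M'=M(M+1)/2-1\ge M^2/2$. Both $\mathcal V$ and $\mathcal V\oplus\R x^M$ are
solution spaces of Euler equations, which are regular at $x=1$.

Let $f$ be analytic, of exact order $M$ at $0$. For $r>0$ there is a unique
$g_r\in\mathcal V$ with
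\[
r^{-M}f(ru)+g_r(1+u)=O(u^{M'}).
\]
As $r\to0$, the left side tends to a nonzero element of
$\mathcal V\oplus\R x^M$, where $x=1+u$. So for small $r$ its order is exactly
$M'$. Moreover $r^Mg_r(1+t/r)$, as a function of $t+r$, belongs to $\mathcal V$
and has coefficients tending to zero.

Start with $f=t^m$, $m\ge3$, and add such a term $k$ times. Then add a small
polynomial that splits the zero at the origin into simple positive zeros. The
result has the form $\sum_jG_j(t+r_j)$, is close to $t^m$, and has at least
$2(m/2)^{2^k}$ small positive zeros. The maps $T_j(t)=t+\e G_j(t+r_j)$ are corner
maps with $\mu_j=0$. If $\e\to0$ fast enough and $\rho\to0$ slowly enough,
$\delta$ keeps these zeros and $|\delta(i\rho)|\ge\rho^{m+1}$.

We do not claim that these maps come from vector fields. For the optimal bound
in Theorem 1, our results leave a gap between $\tau(\lfloor(d/160)^{1/6}\rfloor)$
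and $2^{2^{O(d^2\log d)}}$. Is there a bound of the form $2^{\mathrm{poly}(d)}$?

\end{document}
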